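\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem*{lemma}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{thm}{Theorem}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\g}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\cO}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}

\begin{document}

\title[Saturation in types $E_7$ and $E_8$]{Two is a Saturation Factor for $E_7$,\\ and Twelve for $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract.} Let $G$ be simple of type $E_7$ and let $\lambda_1,\lambda_2,\lambda_3$ be dominant weights with sum in the root lattice. Suppose that $V(N\lambda_1)\otimes V(N\lambda_2)\otimes V(N\lambda_3)$ has a non-zero invariant for some $N>0$. It is shown that it has one for $N=2$. In type $E_8$ the same holds for $N=12$. The factors given by Kapovich and Millson are $144$ and $3600$. The proof starts from an extremal point of the convex set which the $B(\infty)$ crystal attaches to the three weights. It then turns the absence of invariants into a family of differential equations with trivial monodromy.

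\section{Introduction}\label{1}

The base field is $\C$. Throughout, $G$ is a simple, simply connected, simply-laced algebraic group. It has Lie algebra $\g$, maximal torus $T$, Weyl group $W$, root lattice $Q$ and highest root $\theta$. Weights and coweights are identified by the invariant form with $(\theta,\theta)=2$.

\subsection{Convex sets}\label{1.1}
The Kashiwara crystal $B(\infty)$ is the set of integer points of a convex cone. Through this, Berenstein and Zelevinsky \cite{BZ} expressed each tensor product multiplicity as the number of integer points of a rational polytope. In studying the inequalities involved, Joseph \cite{J} determined the extremal points of the convex sets attached to his $S$-graphs, and these points are integral. The extremal points of the multiplicity polytopes need not be. Thus it is not clear that such a polytope has an integer point when it is non-empty. The saturation problem asks by how much it must be dilated to acquire one.

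\subsection{Saturation}\label{1.2}
For a triple $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ of dominant weights, let $R_\lambda$ be the space of invariant linear forms on $V(\lambda_1)\otimes V(\lambda_2)\otimes V(\lambda_3)$. Call $\lambda$ \emph{admissible} if $\sum\lambda_i\in Q$ and $R_{N\lambda}\neq0$ for some $N>0$. A positive integer $k$ is a \emph{saturation factor} if $R_{k\lambda}\ne0$ for all admissible $\lambda$.

Kapovich and Millson \cite{KM1} conjectured that $1$ is a saturation factor for every simply-laced group. In type $A$ this is the theorem of Knutson and Tao \cite{KT}; see also \cite{DW}. In type $D$ it was checked in small rank in \cite{KKM,Ki}, and a general proof is given in the recent preprint \cite{O}. In types $B$ and $C$ one has the factor $2$, see \cite{BK,Sa,HS}. For $E_7$ and $E_8$ the best factors that we have found in the literature are $144$ and $3600$. They come from \cite{KM2} and are tabulated in \cite[Sect.~10]{R}.

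\subsection{The main result}\label{1.3}
\begin{thm}
\leavevmode
\begin{enumerate}
\item[(i)] If $G$ is not of type $E_8$, in particular if it is of type $E_7$, then $2$ is a saturation factor.
\item[(ii)] If $G$ is of type $E_8$, then $12$ is a saturation factor.
\end{enumerate}
\end{thm}

This falls short of the conjecture, which we do not prove for $E_7$ or $E_8$. For $E_7$ it leaves only the question of whether $R_{2\lambda}\ne0$ implies $R_\lambda\neq0$, for $\lambda$ admissible. No computer calculation is used.

\subsection{The method}\label{1.4}
A non-integral extremal point gives a subgroup $M$ of maximal rank and a stable triple of flags for $M$ (Section~\ref{2}). In the cases which matter here, the simple factors of $M$ are of type $A$.

Three flags also define a bundle on $\PP^1$, and $R_\lambda\neq0$ as soon as one of these bundles is trivial. The main new point is Proposition~\ref{3.4}. If $R_\lambda=0$, a bundle which is as near as possible to being trivial gives a one-form $\phi$ such that $d\Psi=s\Psi\phi$ has a solution polynomial in $s$. Letting $s$ tend to infinity forces a certain element of $\g$ to be nilpotent. For the flags coming from $M$ this element can be written down (Section~\ref{5}). Either it is not nilpotent, or it exhibits a non-zero element of $R_{2\lambda}$. Degenerate cases are treated in Section~\ref{6}, using the dimension counts of Section~\ref{4}.

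Several ideas are borrowed. Stabilizers appear as obstructions to saturation in \cite[Sect.~7]{KT}. String parameters are viewed as leading exponents in \cite{Kav}. Bundles are attached to three filtrations in \cite{Kl}, and determinants are used to produce tensor invariants in \cite{DW,Be}. Lemma~\ref{4.4} adapts an argument of Schofield \cite{Sc}, with a theorem of Eisenbud and Harris \cite{EH} in place of one of his genericity hypotheses. The elements of Section~\ref{5} are variants of Kostant's cyclic element \cite{Ko}.

\section{Extremal Points}\label{2}

\subsection{}\label{2.1}
Fix an admissible $\lambda$. Let $Y$ be the product of the closed orbits in the $\PP(V(\lambda_i))$ and let $L=\cO(1,1,1)$. Then $R_{N\lambda}=H^0(Y,L^N)^G$. Thus $R=\bigoplus_NR_{N\lambda}$ is the ring of invariant functions on the affine cone $\hat Y\subset\bigotimes V(\lambda_i)$. It is a domain.

We use the following from \cite[Sects.~2, 3]{BZ}. Fix two opposite flags and restrict the third to the big cell, which is a maximal unipotent subgroup. Parametrize this subgroup by $x_{i_1}(t_1)\cdots x_{i_\ell}(t_\ell)$, for a reduced word of the longest element of $W$. This embeds each $R_{N\lambda}$ in $\C[t_1,\dots,t_\ell]$, compatibly with products. The image is spanned by dual canonical basis elements. The lexicographically largest exponent of such an element is its string parameter. Finally there is a rational polytope $P$, independent of $N$, such that the string parameters occurring in $R_{N\lambda}$ are exactly the integer points of $NP$.

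\subsection{}\label{2.2}
The nodes of the extended Dynkin diagram are the simple roots and $-\theta$. Their \emph{marks} are the coefficients of $\theta$, and $1$ for $-\theta$. A proper subset $J$ of nodes is a base for a connected reductive subgroup $M_J\supset T$. The torsion subgroup of $Q/\Z J$ is cyclic, and its order is the g.c.d. of the marks outside $J$.

Given $\kappa_i\in W\lambda_i$, let $Y_J\subset Y$ be the product of the $M_J$-orbits of the extremal lines of weights $\kappa_i$. It is a product of three flag varieties of $M_J$.

\begin{prop}
There exist $d\geq1$, a proper subset $J$ and weights $\kappa_i\in W\lambda_i$ with the following properties.
\begin{enumerate}
\item[(i)] $R_{d\lambda}\neq0$.
\item[(ii)] The class of $\kappa=\sum\kappa_i$ in $Q/\Z J$ has finite order divisible by $d$. In particular $d$ divides every mark outside $J$.
\item[(iii)] $Y_J$ has $M_J$-semistable points, and these are stable modulo the centre of $M_J$.
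\end{enumerate}
\end{prop}

\begin{proof}
Let $v$ be the lexicographically largest point of $P$. It is extremal, hence rational. Let $d$ be its denominator. Send an element of $R_{N\lambda}$ to its coefficient of $t^{Nv}$. No larger exponent occurs, so this defines a ring homomorphism $R\to\C$. It is non-zero on $R_{N\lambda}$ exactly when $d$ divides $N$. This gives (i).

The homomorphism is a point of $\hat Y/\!/G$, other than the origin, fixed by a primitive $d^{th}$ root of unity $\zeta$. Take $x$ in the unique closed orbit above it. Then $\zeta x=sx$ for some $s\in G$. Replacing $s$ by its semisimple part and conjugating, we can assume that $s\in T$ and that its connected centralizer is some $M_J$. Each component of the fixed locus of $s$ in $Y$ has the form $Y_J$. Hence $x$ lies over some $Y_J$, and $\kappa(s)=\zeta$. As $x$ is $M_J$-semistable, $\kappa$ is trivial on the connected centre of $M_J$. So $\kappa\in\mathbb QJ$ and (ii) holds.

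Among all $(J,\kappa_i)$ which satisfy (ii) and admit a semistable point, take one with $|J|$ minimal. A semistable point which is not stable degenerates to a semistable point fixed by a non-central one-parameter subgroup. The latter point is semistable for a proper Levi subgroup of $M_J$, and its weights are conjugate to the $\kappa_i$ under the Weyl group of $M_J$. Their sum is congruent to $\kappa$ modulo $\Z J$, so (ii) persists. This contradicts minimality.
\end{proof}

\section{Bundles on the Projective Line}\label{3}

\subsection{}\label{3.1}
Let $\mu=(\mu_i)$ be a finite family of dominant weights with sum in $Q$, and define $Y,L,R_\mu$ as before. Fix distinct points $z_i\in\C\subset\PP^1$.

To $y=(y_i)\in Y$ attach a bundle $\mathscr E(y)$ of Lie algebras on $\PP^1$. Away from the $z_i$ it is $\g\otimes\cO$. Near $z_i$ choose a maximal torus for which $y_i$ is a highest weight line, and let sections have a pole of order at most $(\mu_i,\alpha)$ along the weight space $\g_\alpha$. This does not depend on the choice made.

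The $\mathscr E(y)$ form an equivariant algebraic family of topologically trivial bundles for the adjoint group. By Grothendieck's theorem each is isomorphic to $\mathscr E_\gamma=\bigoplus_\alpha\g_\alpha\otimes\cO((\gamma,\alpha))$ for a unique dominant $\gamma\in Q$.

In the smooth stack of such bundles, $\mathscr E_\gamma$ has codimension
$$h^1(\mathscr E_\gamma)=\sum_{\alpha>0}\max\{0,(\gamma,\alpha)-1\}.$$
This equals $0$ for $\gamma=0$, equals $1$ for $\gamma=\theta$, and is at least $2$ otherwise. Indeed if it equals $0$ (resp.\ $1$), then $\gamma$ (resp.\ $\gamma-\theta$) pairs with every root to give $0$ or $\pm1$, and the only such element of $Q$ is zero.

\subsection{}\label{3.2}
\begin{lemma}
If some $\mathscr E(y)$ is trivial, there is an element of $R_\mu$ whose zeros are exactly the $y$ for which $\mathscr E(y)$ is non-trivial.
\end{lemma}

\begin{proof}
On the stack, the inverse determinant of the cohomology of $\mathscr E(-1)$ has a canonical section vanishing exactly at the non-trivial bundles. By \ref{3.1} these form an irreducible divisor $\Theta$ with generic point $\mathscr E_\theta$.

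Let $h$ be the Coxeter number. At $\mathscr E_\theta$ the torus $T$ acts on the one-dimensional versal deformation by $-\theta$. It acts on the inverse determinant by $-\sum_\alpha(\theta,\alpha)\alpha=-2h\theta$. So the divisor of the canonical section is $2h\Theta$.

Similarly the modification at $z_i$ changes the inverse determinant by the character $-\sum_\alpha(\mu_i,\alpha)\alpha=-2h\mu_i$. Thus its pull-back to $Y$ is $L^{2h}$. Since $\operatorname{Pic}Y$ is torsion free, $\Theta$ pulls back to an invariant effective divisor in the class of $L$. Its equation is invariant because $G$ has no non-trivial character.
\end{proof}

\subsection{}\label{3.3}
Now let $\mu$ be a triple, and set $Y^\circ=\{y:\mathscr E(y)\cong\mathscr E_\theta\}$. For $y\in Y^\circ$ the space $H^0(\mathscr E(y)\otimes\Omega^1)$ is one-dimensional. Let $\phi_y=\phi_y(z)dz$ span it. It is a rational one-form with values in $\g$ and poles only at the $z_i$. It generates the subbundle $\cO(2)$, so its values are conjugates of a highest root vector.

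\begin{lemma}
If $R_{2\mu}=0$, then $(\phi_y(x),\phi_y(x'))=0$ for all $y\in Y^\circ$ and all $x,x'\in\C\setminus\{z_i\}$.
\end{lemma}

\begin{proof}
Adjoin $x$ as a fourth point, with weight $\theta$. A fourth flag is a line $\C v$ in the minimal nilpotent orbit. Those with $(\phi_y(x),v)\neq0$ form a big cell.

Take such a $v$, and grade $\g=\bigoplus_{|j|\le2}\g_j$ so that $\g_2=\C\phi_y(x)$ and $\g_{-2}=\C v$. The Harder--Narasimhan filtration of $\mathscr E(y)$ has quotients $\cO(j)^{\dim\g_j}$. Near $x$ it is obtained from the filtration by the $\g_{\geq j}$ through a holomorphic function with values in $\exp\g_{<0}$. This function preserves the modified lattice $\bigoplus\g_j\otimes\cO(-jx)$. Hence the modification twists the $j^{th}$ quotient by $\cO(-j)$, and the modified bundle is trivial.

Lemma~\ref{3.2} for four points now gives an equivariant map $\tau_x:\hat Y\to\g$ of degree one. The function $(\tau_x(y),v)/(\phi_y(x),v)$ has no zero on the big cell, so it is constant. Thus $\tau_x(y)$ is a non-zero multiple of $\phi_y(x)$. Finally $(\tau_x,\tau_{x'})\in R_{2\mu}$.
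\end{proof}

\subsection{}\label{3.4}
Fix $y\in Y^\circ$ and $z_0\in\C\setminus\{z_i\}$, and set $\phi=\phi_y$. In the adjoint representation, let $\Psi(z,s)$ be the solution of
$$\partial_z\Psi=s\,\Psi\,\ad\phi(z),\qquad\Psi(z_0,s)=1.\eqno{(1)}$$

\begin{prop}
If $R_\mu=0$, then $\Psi$ is rational in $z$ and polynomial in $s$. If $R_{2\mu}=0$, then in addition $(\phi(z_0),\Psi(z,s)\phi(z))=0$ for all $z,s$.
\end{prop}

\begin{proof}
Note that $R_{2\mu}=0$ implies $R_\mu=0$. By Lemma~\ref{3.2} no bundle of our family is trivial, so $Y^\circ$ is open in $Y$. On $Y^\circ$ the Kodaira--Spencer map vanishes, since every other fibre of the versal deformation of $\mathscr E_\theta$ is trivial.

Moving the $i^{th}$ flag by $a\in\g$ gives the class of the constant cocycle $a$ on a punctured disc about $z_i$. By Serre duality $(a,\operatorname{Res}_{z_i}\phi_{y'})=0$ for all $a\in\g$ and $y'\in Y^\circ$. Hence $\phi_{y'}$ has a rational primitive $\psi_{y'}$ vanishing at $z_0$. Let $c_i(y')\in\g$ be the constant term of its Laurent series at $z_i$. Integrating term by term shows that $\psi_{y'}-c_i(y')$ is a section of $\mathscr E(y')$ near $z_i$.

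Choose $\phi_{y'}$ holomorphically for $y'$ near $y$. The $c_i$ define a vector field near $y$. Let $y(t)$ be its integral curve through $y$. Thus $y_i(t)=k_i(t)y_i$, where $\dot k_i=c_i(y(t))k_i$ and $k_i(0)=1$. Define $g(z,t)$ in the adjoint group by
$$\dot g=\psi_{y(t)}\,g,\qquad g(z,0)=1.$$
The logarithmic $t$-derivative of $k_i^{-1}g$ is $\Ad(k_i^{-1})(\psi_{y(t)}-c_i(y(t)))$, which is a section of $\mathscr E(y)$ near $z_i$. Consequently $g(\cdot,t)$ is an isomorphism of $\mathscr E(y)$ onto $\mathscr E(y(t))$. In particular it is rational in $z$, with poles of bounded order at the $z_i$ and no other poles.

Being an isomorphism, it satisfies $g^{-1}\phi_{y(t)}=c(t)\phi$ for some scalar function with $c(0)=1$. Therefore $\partial_t(g^{-1}\partial_zg)=c(t)\ad\phi$. So $g(z,t)=\Psi(z,s)$ with $s=\int_0^tc$.

It follows that the Taylor coefficients $\Psi_n(z)$ of $\Psi$ in $s$ lie in a fixed finite-dimensional space of rational functions. By $(1)$, $\Psi_n$ vanishes to order at least $n$ at $z_0$. Hence $\Psi_n=0$ for large $n$. For small $s$ the last assertion is Lemma~\ref{3.3} applied to $y(t)$, and so it holds for all $s$.
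\end{proof}

\section{Three Filtrations}\label{4}

\subsection{}\label{4.1}
Let $V$ be a vector space of dimension $n$ and $\Fl(V)$ the variety of triples of complete flags in $V$. Fix three weakly decreasing sequences of $n$ integers, called weights. Then $y\in\Fl(V)$ gives three filtrations of $V$, the line in each flag having the largest weight. A \emph{general} $y$ is one outside a countable union of proper closed subsets.

Define $E(V)$ to be $V\otimes\cO$ away from the $z_i$ and $\bigoplus_a\cO(k_az_i)u_a$ near $z_i$. Here $(u_a)$ is a basis adapted to the $i^{th}$ flag and $k_a$ is the weight of $u_a$. A subspace $S\subset V$ and its quotient inherit filtrations, and
$$0\to E(S)\to E(V)\to E(V/S)\to0$$
is exact. Write $\deg S=\deg E(S)$. Stability of $y$ means that $\deg S/\dim S<\deg V/\dim V$ for every proper non-zero subspace $S$.

Differentiation in $z$, denoted by a prime, is a connection on $E(V)$ with simple poles at the $z_i$. Note that $\Omega^1(z_1+z_2+z_3)=\cO(1)$.

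\subsection{}\label{4.2}
Let $w$ be a rational function with values in $V$, regular outside the $z_i$, whose values span $V$. Let $F_j$ be the subbundle of $E(V)$ generically spanned by $w,w',\dots,w^{(j-1)}$. Set $d_j=\deg F_j/F_{j-1}$ and call $(d_1,\dots,d_n)$ the \emph{type} of $w$. Differentiation induces non-zero maps
$$a_j:F_j/F_{j-1}\longrightarrow(F_{j+1}/F_j)(1),\qquad1\le j<n,$$
and $a_j$ has $d_{j+1}-d_j+1$ zeros. In particular $d_{j+1}\geq d_j-1$.

At $z_i$ choose a basis adapted both to the $i^{th}$ flag and to the osculating flag of $w$. Number it so that the co-ordinates of $w$ have orders $e_1<\dots<e_n$, and set $\nu_a=e_a+k_a$. The co-ordinate of $w\wedge\dots\wedge w^{(j-1)}$ indexed by a subset $I$ has order $\sum_{a\in I}e_a-\binom j2$. It follows that \emph{the orders of the $a_j$ at $z_i$ are the successive differences of the $\nu_a$, arranged increasingly}. In particular, if no $a_j$ vanishes at $z_i$, then the weights of the $i^{th}$ flag are distinct.

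Let $N_i$ be the number of pairs $(b,a)$ with $0<e_a-e_b\le\nu_a-\nu_b$. Group the indices according to the value of $\nu$. Since the $e_a$ are distinct integers, two groups of sizes $r,r'$ whose values differ by $\delta$ contribute at most
$$\min\{r,r'\}\,\delta\eqno{(2)}$$
to $N_i$, and of course at most $rr'$. If the weights of the flag are all congruent modulo $2$, then $e_a-e_b\equiv\nu_a-\nu_b$ modulo $2$. In that case the contribution is at most
$$\min\{r,r'\}\,\lceil\delta/2\rceil.\eqno{(3)}$$

\begin{lemma}
Prescribe the $e_a$ and $k_a$ at each $z_i$. The pairs $(y,\C w)$ for which the Wronskian of $w$ has at most $f$ distinct zeros outside the $z_i$ form a set of dimension at most $n^2-1+f+\sum N_i$.
\end{lemma}

\begin{proof}
The Wronski map is finite \cite{EH}. That is, only finitely many $n$-dimensional spaces of polynomials of bounded degree have a given Wronskian up to a scalar. So the span of the co-ordinates of $w$ depends on at most $f$ parameters, and $\C w$ on $n^2-1$ more.

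Given $w$, the $i^{th}$ flag lies in a Bruhat cell relative to the osculating flag. The dimension of this cell is at most the number of pairs $b<a$ with $k_a\geq k_b$, which is $N_i$.
\end{proof}

Multiplying $w$ by a rational function, we may remove its zeros outside the $z_i$. The zeros of its Wronskian there are then those of the $a_j$. Since $\dim\Fl(V)=3\binom n2$, the $y$ admitting such a $w$ have codimension at least
$$\binom{n-1}2-f-\sum N_i,\eqno{(4)}$$
where $f$ is now the number of zeros of the $a_j$ outside the $z_i$.

\subsection{}\label{4.3}
Consider the pairs $(y,S)$ in which $S$ has prescribed dimension and prescribed Schubert positions relative to the three flags. They form an irreducible variety. Write its dimension as $\dim\Fl(V)+e$. The triples of flags induced on $S$ and on $V/S$ can be chosen independently, and the remaining choices have constant dimension. We use two consequences.

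\begin{enumerate}
\item[(a)] Suppose that a general $y$ admits such an $S$ whose induced flags, on $S$ or on $V/S$, lie in an invariant subset of codimension $c$. Then $e\geq c$.
\item[(b)] Suppose that $S$ is spanned by the values of a section $w$ of $E(V)(t)$. Then $e\le h^0(E(V/S)(t))$.
\end{enumerate}

For (b), note that the fibre over $y$ has dimension at least $e$ at $S$. Its tangent vectors are filtered maps $S\to V/S$, and such a map is determined by its effect on $w$.

\subsection{}\label{4.4}
\begin{lemma}
Let $y$ be general. If $h^1(E(V))\neq0$, then $\chi(E(V/S))<0$ for some subspace $S$. If $h^0(E(V))\neq0$, then $\chi(E(S))>0$ for some subspace $S$. In particular, if $y$ is stable and $\deg V=p$ with $0\le p<n$, then $E(V)\cong\cO(1)^p\oplus\cO^{n-p}$.
\end{lemma}

\begin{proof}
Twisting amounts to shifting weights. So the second assertion is Serre dual to the first, and the third follows from both. We prove the first by induction on $n$. If $h^0(E(V))=0$, take $S=0$.

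Otherwise consider the pairs $(y,\C w)$ with $w$ a non-zero section. Those with $h^0$ minimal form an irreducible open subset, of dimension $\dim\Fl(V)+h^0-1$. Shrink it so that the span $S$ of the values of $w$ has constant dimension $r$ and constant Schubert positions. Being open, it contains pairs for which the flags on $V/S$ are general.

Apply Lemma~\ref{4.2} to $S$. The Wronskian has $\binom r2-\sum_{i,a}e_a$ zeros outside the $z_i$. All the $\nu_a$ are non-negative, so $N_i\le\sum_a\nu_a$. Hence the flags on $S$, together with $\C w$, depend on at most
$$r^2-1+\tbinom r2+\deg S=\dim\Fl(S)+\chi(E(S))-1$$
parameters. Thus $h^0(E(V))\le e+\chi(E(S))$. By \ref{4.3}(b) this gives $h^1(E(V))\le h^1(E(V/S))$. Now apply the induction hypothesis to $V/S$.
\end{proof}

\section{Cyclic Elements}\label{5}

\subsection{}\label{5.1}
Take $d,J,\kappa_i$ as in Proposition~\ref{2.2}, and set $M=M_J$. We work with a multiple $\mu=r\lambda$, so with the weights $r\kappa_i$, in one of the following situations.
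$$
\begin{array}{c|c|c|c|c|c}
J&r&m&\fl&(n_j)&(p_j)\\ \hline
3A_2&1&3&E_6&(3,3,3)&(1,1,1)\\
2A_3+A_1&2&2&D_6&(4,4)&(2,2)\\
A_5+A_2&1\text{ or }2&3&E_7&(6,3)&(2,1)\\
2A_4&6&5&E_8&(5,5)&(2,1)
\end{array}
$$
The values of $d$ in the four rows are $3,4,3,5$. The integer $m$ is the order of the class of $r\kappa$ in $Q/\Z J$. The root spaces in this class form an $M$-module $\fl^{(1)}$. It generates a simple subalgebra $\fl=\bigoplus_{j\in\Z/m}\fl^{(j)}$, with
$$\fl^{(0)}=\bigoplus_j\mathfrak{sl}(V_j),\qquad\fl^{(1)}=\bigotimes_j\Lambda^{p_j}V_j,\qquad\dim V_j=n_j.$$
Here the standard modules $V_j$ are suitably numbered and, where necessary, replaced by their duals. In the third row, passing from $r=1$ to $r=2$ replaces each $V_j$ by its dual.

These are the gradings defined by one node of the extended diagram of $\fl$, see \cite[Ch.~8]{Kac}. In particular $\fl^{(j)}$ is spanned by $j$-fold brackets of elements of $\fl^{(1)}$, for $1\le j\le m$.

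Let $y$ be a general point of $Y_J$. It gives a general stable triple of filtrations on each $V_j$. After a shift of weights, $\deg V_j=p_j$. By Lemma~\ref{4.4},
$$E(V_j)\cong\Pi_j\oplus\cO^{n_j-p_j},\qquad\Pi_j\cong\cO(1)^{p_j}.$$
In the second row the factor $A_1$ has even degree. It gives a trivial bundle and plays no further role.

The bundle $\mathscr E(y)$ comes from $M$, and its central degree is zero since $\kappa\in\mathbb QJ$. So its type is the highest weight of $\fl^{(1)}$, which is a root. We conclude that $y\in Y^\circ$ and that $\phi_y(z)$ spans $\bigotimes_j\Lambda^{p_j}\Pi_j(z)$.

\subsection{}\label{5.2}
Fix one factor, drop the index $j$, and view $\Pi(z)$ as a moving subspace of $V$. Call $\Pi$ \emph{non-degenerate} if the following hold.
\begin{enumerate}
\item[(N1)] It lies in no fixed hyperplane and contains no fixed line.
\item[(N2)] If $p=2$ and $n\geq5$, no fixed plane meets every $\Pi(z)$ non-trivially.
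\end{enumerate}

Assume $\Pi$ non-degenerate. Near a general point $z_0$ we choose a moving frame of $V$ and give degrees to its vectors. In each case differentiation lowers degree by at most one. Let $A$ be its component of degree $-1$ at $z_0$, and let $\omega$ span $\Lambda^p\Pi$.

\begin{enumerate}
\item[(A)] Suppose that $\Pi=\langle w\rangle$ or $\Pi=\langle w,w'\rangle$. For $p=2$ this happens when $\Pi+\Pi'$ has rank $3$. Take the frame $w^{(j)}$, in degree $-j$.
\item[(B)] Suppose that $\Pi=\langle w,v\rangle$ and that the $w^{(j)},v^{(j)}$ with $j<n/2$ form a frame. Give them degree $-j$.
\end{enumerate}

In the remaining cases $n\geq5$ and $\Pi+\Pi'$ has rank $4$. Moreover $\Pi=\langle w,v\rangle$ with $w''\in\Pi+\Pi'$. By (N1), the vectors $w,w',v,v',\dots,v^{(n-3)}$ form a frame. Write $w''\equiv bv'+av$ modulo $\langle w,w'\rangle$.

\begin{enumerate}
\item[(C)] Suppose $b\neq0$. Give $w,w',v^{(j)}$ the degrees $1,0,-j$.
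\item[(D)] Suppose $b=0$. Then $a\neq0$ by (N2). Give $w,w',v^{(j)}$ the degrees $2,1,-j$. In this case we call $\Pi$ \emph{exceptional}.
\end{enumerate}

The vector $\omega$ is always homogeneous.

\begin{lemma}
In cases {\rm(A)--(C)} the degree of $\omega$ is maximal in $\Lambda^pV$. If $Z\in\mathfrak{sl}(V)$ has degree zero, commutes with $A$ and satisfies $Z\omega=c\,\omega$, then $c=0$.
\end{lemma}

\begin{proof}
The first claim is clear. In case (A), $Z=0$. In case (B), $Z$ acts by the same traceless matrix in each degree, so it kills $w\wedge v$.

In case (C), $A$ has a Jordan block of size $n-1$ generated by $w$, and a block of size one spanned by $x=v-w'/b$. Then $Z$ acts on these by scalars $t$ and $-(n-1)t$. Since $\omega=w\wedge x+b^{-1}w\wedge w'$, we obtain $c=-(n-2)t=2t$. So $c=0$.
\end{proof}

\subsection{}\label{5.3}
Suppose that all the $\Pi_j$ are non-degenerate. Rescale each frame to have determinant one, and shift its degrees to have sum zero. This grades $\g$ by a semisimple element $\xi\in\fl^{(0)}$. Let $\mathbf a\in\fl^{(0)}$ be the sum of the elements $A$ for the various factors. Let $\mathbf e\in\fl^{(1)}$ be $\phi_y(z_0)$ written in these frames. They are homogeneous, of degrees $-1$ and $q>0$ say. Set $X=\mathbf a+\mathbf e$.

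\begin{lemma}
If $R_\mu=0$, then $X$ is nilpotent. If $R_{2\mu}=0$, then $(\mathbf e,(\ad X)^k\mathbf e)=0$ for all $k\geq0$.
\end{lemma}

\begin{proof}
Let $B(z)$ be the action of the frames on $\g$, and set $\Gamma(z,s)=B(z_0)^{-1}\Psi(z,s)B(z)$. For real $u>0$ put
$$\Gamma_u(\zeta)=u^{-\ad\xi}\,\Gamma(z_0+\zeta/u,\,u^{q+1})\,u^{\ad\xi}.$$
Then $\Gamma_u(0)=1$, and $(1)$ gives $\partial_\zeta\Gamma_u=\Gamma_u(\ad X+O(1/u))$. So $\Gamma_u(\zeta)$ tends to $\exp(\zeta\ad X)$ as $u\to\infty$, uniformly on compact sets.

If $R_\mu=0$, then $\Gamma$ is polynomial in $s$ by Proposition~\ref{3.4}. Hence the coefficient of $\zeta^k$ in $\Gamma_u$ is $O(u^{C-k})$, with $C$ independent of $k$. Thus $(\ad X)^k=0$ for $k>C$.

If $R_{2\mu}=0$, the same proposition gives $(\mathbf e,\Gamma_u(\zeta)\mathbf e)=0$, because $\mathbf e$ is homogeneous. Now pass to the limit.
\end{proof}

\subsection{}\label{5.4}
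\begin{prop}
If all the $\Pi_j$ are non-degenerate, then $R_{2\mu}\neq0$. If moreover none is exceptional, then $R_\mu\neq0$.
\end{prop}

\begin{proof}
Suppose first that none is exceptional. By Lemma~\ref{5.3} it is enough to show that $X$ is not nilpotent. If it were, there would exist $H\in\fl$ with $[H,X]=X$.

Let $\sigma$ be the automorphism of $\fl$ which acts on the part of $\fl^{(j)}$ of degree $\delta$ by
$$\exp\Big(\frac{2\pi i}m\Big(j-\frac\delta{q+1}\Big)\Big).$$
It has finite order and $X$ is an eigenvector for it. So we can take $H$ to be fixed by $\sigma$.

By Lemma~\ref{5.2} the degrees in $\fl^{(1)}$ are at most $q$. By \ref{5.1} and duality, those in $\fl^{(j)}$ lie in $[-(m-j)q,\,jq]$ for $0<j<m$. Those in $\fl^{(0)}$ lie in $[-mq,mq]$. A fixed vector requires $\delta\equiv j(q+1)$ modulo $m(q+1)$. Hence $H$ lies in $\fl^{(0)}$ and has degree zero.

It follows that $[H,\mathbf a]=\mathbf a$ and $[H,\mathbf e]=\mathbf e$. Then $Z=H+\xi$ commutes with $\mathbf a$, and $[Z,\mathbf e]=(q+1)\mathbf e$. As $\mathbf e$ is the tensor product of the vectors $\omega$, each of these is an eigenvector for the corresponding component of $Z$. By Lemma~\ref{5.2} the eigenvalues are zero, a contradiction.

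Suppose now that $\Pi_1$ is exceptional, so that $\fl$ is of type $E_7$ or $E_8$. Let $\beta_k$ be the root which takes the $k^{th}$ frame vector of $V_1$ to the next one, and define $\gamma_k$ likewise for $V_2$. Then $\mathbf a$ is a sum of non-zero root vectors, one for each $\beta_k$ and each $\gamma_k$.

The plane $\Pi_1$ is spanned by the first and third frame vectors. So $\mathbf e$ is a root vector, of root $\eta$ say, and
$$(\eta,\beta_1)=(\eta,\beta_3)=(\eta,\gamma_1)=-1,\qquad(\eta,\beta_2)=1.$$
The other $\beta_k,\gamma_k$ are orthogonal to $\eta$. Thus $\eta$, the $\gamma_k$ and the $\beta_k$ with $k\ne2$ form the Dynkin diagram of $\fl$, with $\eta$ at the branch node. They are therefore a base. In the two cases one has
\begin{align*}
-\beta_2&=3\eta+2\beta_1+3\beta_3+2\beta_4+\beta_5+2\gamma_1+\gamma_2,\\
-\beta_2&=5\eta+3\beta_1+4\beta_3+2\beta_4+4\gamma_1+3\gamma_2+2\gamma_3+\gamma_4.
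\end{align*}
So $\beta_2$ has height $-\ell$, with $\ell=14$ and $\ell=24$ respectively. The two largest exponents of $\fl$ are $13,17$ and $23,29$ respectively. Hence $\beta_2$ is the only root of height $-\ell$.

Write $X=X_0+\mathbf b$, where $\mathbf b$ is the component of root $\beta_2$. Then $X_0$ is a principal nilpotent element for our base. Choose a root vector $\mathbf c$ for $\beta_2-\eta$ such that $[\mathbf e,\mathbf c]=\mathbf b$. By the uniqueness of $\beta_2$ we have $[X_0,\mathbf c]=\mathbf b$. For reasons of height, $[\mathbf c,\mathbf b]=0$. So $\exp\ad\mathbf c$ takes $X$ to $X_0$ and $\mathbf e$ to $\mathbf e-\mathbf b$. Comparing heights,
$$(\mathbf e,(\ad X)^{2\ell}\mathbf e)=(\mathbf b,(\ad X_0)^{2\ell}\mathbf b).$$
This is non-zero, since $(\ad X_0)^{2\ell}$ maps the line of height $-\ell$ isomorphically onto that of height $\ell$. By Lemma~\ref{5.3}, $R_{2\mu}\neq0$.
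\end{proof}

\textbf{Remark.} In the exceptional case $X$ is nilpotent. This is one reason why the argument gives the factor $2$ rather than $1$.

\section{Degenerate Curves}\label{6}

In \ref{6.1}--\ref{6.4}, $V$ carries a general stable triple of filtrations with $\deg V=p$, and $\Pi=\cO(1)^p\subset E(V)$.

\subsection{}\label{6.1}
Suppose $p=2$. Differentiation induces a constant matrix
$$\partial:\Pi=\cO(1)^2\longrightarrow(E(V)/\Pi)(1)=\cO(1)^{n-2}.$$
Hence the subbundle $\Pi+\Pi'$ has degree $2$. By stability it is not a fixed proper subspace. In particular $\partial\ne0$. A fixed line in $\Pi$ would be $\ker\partial=\cO(1)$, which stability also forbids.

Let $n\geq5$ and let $S$ be a fixed plane violating (N2). Then $S=\langle w,w'\rangle$ with $w\in\Pi$ and $w'\notin\Pi$. If $\partial$ had rank one, $\Pi+\Pi'=\Pi+S$ would be fixed. So $\partial$ is injective. If $w$ generates a line bundle of degree $c$, the quotient of $E(S)$ by it then has degree $c-1$. Thus \emph{$\deg S$ is odd}.

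Note also that $n\deg S-p\dim S$ is unchanged by a shift of weights, for any subspace $S$. Hence in the setting of \ref{5.1},
$$n\deg S-p\dim S\equiv0\pmod r.\eqno{(5)}$$

\begin{lemma}
In rows one, two and four of the table in \ref{5.1}, every $\Pi_j$ is non-degenerate. In row three, $\Pi_2$ is non-degenerate.
\end{lemma}

\begin{proof}
Suppose that $\Pi$ spans a proper subspace $S$.

Take $p=1$. The type of $\Pi$ in $S$ begins with $1$ and drops by at most one at each step. If $\dim S\le2$, then $\deg S\geq1$, against stability. This settles $n=3$. For $n=5$, stability leaves $(\dim S,\deg S)=(3,0),(4,0),(4,-1),(4,-2)$. None of these satisfies $(5)$ with $r=6$.

Take $p=2$. Then $S$ strictly contains $\Pi+\Pi'$, which settles $n=4$. For $n=5$, the rank of $\Pi+\Pi'$ is $3$, and $\dim S=4$. Then $\deg S\geq1$, with equality by stability. This contradicts $(5)$. A plane of odd degree also contradicts $(5)$, so (N2) holds.
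\end{proof}

\subsection{}\label{6.2}
It remains to consider $n=6$, $p=2$. Suppose that $\partial$ is injective and that some non-zero $w\in\Pi$ satisfies $w''\in\Pi+\langle w'\rangle$. This covers both the exceptional case and the failure of (N2). Define subbundles
$$F_1=\langle w\rangle,\quad F_2=\langle w,w'\rangle,\quad F_3=\Pi+F_2,\quad F_4=\Pi+\Pi',\quad F_5=F_4+F_4'.$$

The map $F_4/\Pi=\cO^2\to(E(V)/F_4)(1)=\cO(1)^2$ is a matrix of linear forms of rank one. Its kernel is $F_3/\Pi\cong F_2/F_1\cong F_1(-1)$. Either this kernel is $\cO(-1)$ and $F_5/F_4=\cO$, or it is $\cO$ and $F_5/F_4$ is $\cO(-1)$ or $\cO$. So the degrees of the successive quotients are
$$(0,-1,2,1,0,0),\qquad(1,0,1,0,-1,1)\qquad\text{or}\qquad(1,0,1,0,0,0).\eqno{(6)}$$

\subsection{}\label{6.3}
Call a subspace \emph{pure} if each of its three induced filtrations has a single weight.

\begin{lemma}
Let $n=6$, $p=2$, and suppose $\Pi$ is degenerate. Then every flag has a repeated weight, and one of the following holds.
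\begin{enumerate}
\item[(i)] $V^*$ has a pure subspace of dimension $3$.
\item[(ii)] $V$ has a plane of degree $-1$, and some flag has no weight of multiplicity $\geq3$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Suppose that a plane $S$ violates} (N2). Then $E(S)=F_2$, and stability selects the first sequence in $(6)$. The bundle $F_5$ has degree $2$, so it is not fixed. Thus we have functions of type $(0,-1)$ in $S$ and of type $(2,1,0,0)$ in $V/S$. Between them the maps $a_j$ have only one zero. At a point $z_i$ other than this zero, the weights of $S$ are distinct and so are those of $V/S$. This gives (ii).

By $(2)$ and $(4)$ the flags on $V/S$ lie in codimension at least $2$. By \ref{4.3}(a), $S$ moves in a family of dimension at least $2$ with constant Schubert positions. The boundary of a Schubert variety in a Grassmannian is a hyperplane section. Apply this twice for the $i^{th}$ flag. We find in the closure of the family a plane whose Schubert cell for that flag has dimension smaller by at least $2$. If the weights of the flag were distinct, this plane would have degree at least $1$, against stability. So every flag has a repeated weight.

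\emph{Suppose that $\Pi$ spans a proper subspace $S$.} We claim that $S$ is a hyperplane of degree $1$. If $\partial$ is injective, then $\dim S=5$ and $\deg S\geq1$, and stability gives equality.

Otherwise $\Pi=\langle w,w'\rangle$, with $w$ a section of $\Pi(-1)$. If the claim fails, then $w$ has type $(1,1,0,-1)$, $(1,1,0,-1,-1)$ or $(1,1,0,-1,-2)$ in $S$. By \ref{4.2}, $f+\sum N_i$ is at most $1,3,1$ respectively. So $(4)$ and \ref{4.3}(a) give $e\geq2,3,5$. On the other hand $E(V/S)$ is globally generated, so \ref{4.3}(b) gives $e\le\deg V/S=1,2,3$. This proves the claim.

Thus $S^\perp$ is a line of degree $-1$ in $V^*$. Let $U\subset V^*$ consist of the vectors whose three weights are at least those of $S^\perp$. By stability no line of $V^*$ has degree $\geq0$. Hence $U$ is pure and $E(U)=\cO(-1)^k$, where $k=\dim U$. If $k\geq3$ we have (i), and then every flag has a repeated weight.

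Suppose $k\le2$. The map $E(U)\to\Pi^*=\cO(-1)^2$ is constant and kills $S^\perp$. So $E(V^*/U)$, which has degree $k-2$, maps onto $\cO(-1)^{3-k}$. The kernel has degree $1$, whence $h^0(E(V^*/U)(-1))\neq0$.

Now $U$ is the only subspace in its Schubert positions. By \ref{4.3}(a) the flags on $V^*/U$ are therefore general. By Lemma~\ref{4.4}, $V^*/U$ has a subspace of positive degree, necessarily proper. Its inverse image in $V^*$ has slope at least $(1-k)/(k+1)\geq-1/3$, against stability.
\end{proof}

\subsection{}\label{6.4}
\begin{lemma}
Let $n=6$, $p=2$. Suppose that in each flag some weight is repeated and all weights are congruent modulo $2$. Then $\Pi$ is not exceptional.
\end{lemma}

\begin{proof}
Otherwise $w$ spans $V$ and its type is given by $(6)$. The numbers of zeros of $(a_2,a_4,a_5)$ are $(4,0,1)$, $(2,0,3)$ or $(2,1,1)$, while $a_1,a_3$ have none. Every $z_i$ is a zero, since each flag has a repeated weight. As $y$ is general, $(4)$ gives $f+\sum N_i\geq10$. We show from $(3)$ that this sum is at most $9$.

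In the first two cases there are five zeros in all. Let $a_2$ and $a_5$ vanish at $z_i$ to orders $k$ and $l$, so that $k+l\le3$. Then
$$N_i\le\begin{cases}
2\lceil k/2\rceil\le k+1,&\text{if }l=0,\\
\lceil l/2\rceil\le l,&\text{if }k=0,\\
2\lceil k/2\rceil+\lceil(k+l)/2\rceil+\lceil l/2\rceil=k+l+2,&\text{if }k,l>0.
\end{cases}$$
In the first case at most one point has $l>0$. In the second at most two points have $k>0$. Either way the sum is at most $5+4$.

In the third case there are four zeros. So at most one $z_i$ carries two of them, and none carries more. A single zero contributes at most $2$, and at most $1$ if it belongs to $a_5$. Two zeros at the same $z_i$ contribute at most $6$ if they belong to $a_2$ and $a_4$, and at most $4$ otherwise. The sum is therefore at most $\max\{6+2+1,\,4+2+2\}=9$.
\end{proof}

\subsection{}\label{6.5}
We can now prove Theorem~\ref{1.3}. Let $\lambda$ be admissible and take $d,J$ as in Proposition~\ref{2.2}. Recall that $R_{k\lambda}\ne0$ whenever $d$ divides $k$.

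For (ii), the marks of $E_8$ are at most $6$, so we may assume $d=5$. Then $J=2A_4$. Lemma~\ref{6.1} and Proposition~\ref{5.4}, applied to $\mu=6\lambda$, give $R_{12\lambda}\neq0$.

For (i), the marks are at most $4$, so we may assume that $d$ is $3$ or $4$. If $d=4$, then $J=2A_3+A_1$. If $d=3$, then $J=3A_2$ or $J=A_5+A_2$. In the first two of these three cases no $\Pi_j$ can be exceptional. So Lemma~\ref{6.1} and Proposition~\ref{5.4} give $R_{2\lambda}\neq0$ and $R_\lambda\neq0$ respectively.

Let $J=A_5+A_2$, and take $y$ general for both $\lambda$ and $2\lambda$. For $\lambda$ we have a moving plane $\Pi$ in the six-dimensional module $V$. For $2\lambda$ we have a moving plane $\widetilde\Pi$ in $V^*$. If $\Pi$ is non-degenerate, then $R_{2\lambda}\neq0$ by Proposition~\ref{5.4}. Assume that it is degenerate, so that Lemma~\ref{6.3} applies to $\Pi$.

We claim that $\widetilde\Pi$ is non-degenerate. If not, apply Lemma~\ref{6.3} to it as well. Alternative (ii) is excluded. Indeed the weights are doubled, so that $\deg S/2-1/3$ lies in $\frac13\Z$ for every plane $S\subset V^*$, and $\deg S$ is even. Hence $V$ has a pure subspace of dimension $3$, and every flag has a weight of multiplicity $\geq3$. This forces alternative (i) for $\Pi$, so $V$ also has a pure quotient of dimension $3$.

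By stability this subspace and this quotient have different slopes. Their weights therefore differ for some flag, whose multiplicities must be $(3,3)$. The three partial flag varieties then have total dimension at most $9+12+12=33$. Since $\dim SL(V)=35$, there can be no stable point. This proves the claim.

Every flag has a repeated weight by Lemma~\ref{6.3}, so $\widetilde\Pi$ is not exceptional by Lemma~\ref{6.4}. Proposition~\ref{5.4}, applied to $\mu=2\lambda$, now gives $R_{2\lambda}\neq0$. \qed

\end{document}
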